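\documentclass[10pt]{article}
\usepackage{a4}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\bT}{\mathbb T}
\newcommand{\bD}{\mathbb D}
\newcommand{\bP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\gm}{\mathfrak m}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ent}{\operatorname{Ent}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\step}[2]{\medskip\noindent{\bf $\bullet$ Step #1: }{\it #2}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{\bf Charge Renormalization in Quantum Electrodynamics.\\ Landau's formula beyond the mean-field approximation.}
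\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study four-dimensional Quantum Electrodynamics on a Euclidean lattice, with a massless photon and dynamical Wilson fermions. We make no mean-field approximation and no formal expansion in the bare coupling $\alpha$. The ultraviolet cut-off $\Lambda$ may be exponentially large in $1/\alpha$: we assume that $\alpha\log(\Lambda/m)$ is below a fixed small constant, where $m$ is the physical mass. Our estimates are uniform in the volume.

We prove that the bare mass can be chosen so that the electron propagator is close, after a wavefunction renormalization, to the free propagator of mass $m$. For this choice, the electromagnetic field is close to a free Maxwell field whose coupling is given by Landau's formula
$$\frac1{\alpha_{\rm ph}}=\frac1\alpha+\frac{2N}{3\pi}\log\frac\Lambda m+O(1),$$
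where $N$ is the number of fermion species. This holds up to exponentially many Compton lengths. The lower bound on the photon propagator holds at all distances, so the photon remains massless.
\end{abstract}

\section{Introduction}
Once the fermions have been integrated out, Euclidean Quantum Electrodynamics (QED) with $N$ charged species is described by the formal measure
\begin{equation}\label{formal}
d\mu(A)=\frac1Z\exp\left(-\frac1{8\pi\alpha}\int_{\R^4}|F|^2\right)\det\big(\gamma\cdot(\partial+iA)+m_0\big)^N\,dA,\qquad F=dA.
\end{equation}
It needs an ultraviolet cut-off $\Lambda$, and the \emph{bare} parameters $\alpha$ and $m_0$ differ from the observed ones, $\alpha_{\rm ph}$ and $m$. By summing the leading logarithms of perturbation theory, Landau, Abrikosov and Khalatnikov \cite{LAK} found
\begin{equation}\label{landau}
\alpha_{\rm ph}\simeq\frac{\alpha}{1+\frac{2N\alpha}{3\pi}\log(\Lambda/m)}.
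\end{equation}
This formula describes the regime where $\alpha$ is small and $\alpha\log(\Lambda/m)$ is of order one. Every order of perturbation theory then contributes to the limit of $\alpha_{\rm ph}/\alpha$. Our purpose is to prove \eqref{landau} for the lattice version of \eqref{formal}, when $\alpha\log(\Lambda/m)\leq\tau$ with $\tau>0$ a fixed constant.

Our starting point is the work of Hainzl, Lewin and Solovej \cite{HLSo}. Neglecting photons and keeping only Hartree-Fock states, they constructed the vacuum by a thermodynamic limit at fixed $\Lambda$. They proposed to study such a limit for the full model. They also raised the renormalization problem, which is to express the bare parameters through the physical ones and to control the theory when $\Lambda$ is large. In mean-field theory without the exchange term, \eqref{landau} was derived in \cite{HLSe,GLS1}, and the regime of fixed $\alpha\log\Lambda$ was analyzed by Gravejat, Lewin and S\'er\'e in \cite{GLS2}. The electromagnetic field is classical in all these works.

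With a quantized field, QED is known to be renormalizable as a formal power series \cite{FHRW,KK}. The closest non-perturbative result is due to Dimock and Hurd \cite{DH}. They proved that the photon field becomes free at large distances when the fermions are heavy on the scale of the cut-off, a case in which there is no large logarithm. According to the recent account of Fabbri, Mastropietro and Renzi \cite{FMR}, the rigorous results in four dimensions require either the fermion mass or a photon mass to be of the order of $\Lambda$. These authors list an exponentially large cut-off among the requirements on a physically meaningful construction. Numerical studies of the renormalized charge can be found in \cite{Goc}.

\medskip

We now describe our results. We use Wilson fermions on a large torus, with a very small twisted mass which keeps the determinant away from zero. Theorem \ref{thm_charge} says that, for a suitable bare mass, the covariance of $F$ is that of a free Maxwell field with the momentum-dependent coupling
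$$\frac{\alpha}{1+\frac{2N\alpha}{3\pi}\log_+\frac{\Lambda}{|k|+m}}+O(\alpha^2),$$
and that $F$ is nearly Gaussian. Theorem \ref{thm_mass} shows that $m$ is the mass seen in the electron propagator. In Theorem \ref{thm_limit} we let $\Lambda/m\to\infty$ with $\alpha\log(\Lambda/m)\to t$. We obtain a free Maxwell field with the charge renormalization constant $Z_3=(1+2Nt/3\pi)^{-1}$.

The proof uses no cluster expansion. We apply a gauge covariant block transformation to the Dirac operator alone, following Ba{\l}aban, O'Carroll and Schor \cite{BOS1,BOS2} (see \cite{Dim} for its use in three dimensions). After each step we truncate the deviation from the free operator. This deviation grows in the supremum norm, because of the mass, but its response to a change of $F$ \emph{contracts} in $\ell^2$. Each of the $O(\log(\Lambda/m))$ scales therefore adds a bounded amount to the Hessian of the truncated action. When $\alpha\log(\Lambda/m)$ is small, this action is uniformly convex. Gaussian concentration then allows us to tune the bare mass, and it shows that the truncations act with probability $e^{-c/\alpha}$.

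It remains to remove the truncations. Each of them modifies the Dirac operator by a matrix of rank at most four, so it costs at most $O(\log(\Lambda/m))$ in an upper bound on the logarithm of the determinant. On the other hand, creating one costs $c/\alpha$ in the Maxwell action. Talagrand's transport inequality turns this into a bound on the entropy per unit volume of the true measure relative to the truncated one.

The use of convexity for massless fields goes back to \cite{BL,NS}. Delgadino and Smith \cite{DS} have used Talagrand's inequality to compare a two-dimensional field theory with a Gaussian one. We factor out the gauge phase from kernels as in magnetic perturbation theory \cite{Nen}.

We do not prove that $\alpha_{\rm ph}\to0$ when $\Lambda\to\infty$ at \emph{fixed} $\alpha$. This and the other limitations of our results are discussed in Section \ref{sec_ren}.

\medskip

Section \ref{sec_model} contains the definition of the model and the statements. All the longer proofs are collected in Section \ref{sec_proofs}.

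\section{Model and main results}\label{sec_model}

\subsection{Lattice QED on the torus}
We take the lattice spacing as the unit of length. Thus $\Lambda=1$, and $m$ stands for $m/\Lambda$.

\subsubsection*{Notations}
For positions, $|x|$ is the $\ell^1$ norm. For momenta and $4\times4$ matrices, $|\cdot|$ is the Euclidean norm. The Dirac matrices $\gamma_1,\dots,\gamma_4$ are Hermitian, and $\gamma_5=\gamma_1\gamma_2\gamma_3\gamma_4$. We write $\Re M=(M+M^*)/2$.

A gauge field is a real function $A(x,y)=-A(y,x)$ on the oriented bonds of $\Z^4$. Its field strength $F=dA$ is a function on plaquettes, that is, a 2-form. For arbitrary $x$ and $y$, we let $A(x,y)$ be the sum of $A$ along a shortest lattice path from $x$ to $y$, averaged over all such paths. If $u(x,y)$ is a kernel with values in $4\times4$ matrices, we set
$$[u]_A(x,y)=e^{iA(x,y)}u(x,y).$$
A translation-invariant kernel $u(x-y)$ has the symbol $\widehat u(p)=\sum_xe^{-ip\cdot x}u(x)$. The Wilson-Dirac operator is $[D_0]_A$, where
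$$\widehat D_0(p)=\sum_{\mu=1}^4\big(i\gamma_\mu\sin p_\mu+1-\cos p_\mu\big).$$

\subsubsection*{The measure}
Let $\bT_n=\Z^4/n\Z^4$. Periodic kernels on $\Z^4$ act on periodic functions, hence on $\ell^2(\bT_n,\mathbb C^4)$. Let $\cF_n$ be the space of the 2-forms $dA$ with $A$ periodic, equipped with the $\ell^2$ scalar product of $\bT_n$. We denote by $\bP$ the orthogonal projector onto $\cF_n$. To each $F\in\cF_n$ we associate the unique $A\perp\ker d$ with $dA=F$; this is the Landau gauge without zero modes. The model is the probability measure on $\cF_n$
\begin{equation}\label{def_mu}
\fbox{$\displaystyle d\mu(F)=\frac1Z\,e^{-\|F\|_2^2/(8\pi\alpha)}\,|\det\bD|^N\,dF,\qquad \bD=[D_0]_A+m_0+i\eta\gamma_5.$}
\end{equation}
Here $m_0\in\R$ is the bare mass and $\eta>0$ is a twisted mass \cite{FGSW}. Since $\gamma_5([D_0]_A+m_0)$ is self-adjoint,
\begin{equation}\label{eta_bound}
\bD^*\bD\geq\eta^2.
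\end{equation}
For even $N$, the weight $|\det\bD|^N$ is exactly the fermion determinant of $N$ species, half of them with twisted mass $\eta$ and half with $-\eta$. For odd $N$, the phase of the determinant is discarded. We shall take $\eta$ much smaller than $m$.

\subsection{Charge renormalization}
For a periodic kernel on $\Z^4$, let $\Tr u=\sum_{x\in\bT_n}\tr u(x,x)$ be its trace per period. The \emph{one-loop polarization} $\Pi_m$ is the Hessian at $F=0$ of the function
$$F\in\cF_n\mapsto-\Re\Tr\log([D_0]_A+m).$$
We introduce
$$\cC_m=\Big(\frac1{4\pi\alpha}+N\Pi_m\Big)^{-1}\bP,\qquad
\alpha(k)=\frac{\alpha}{1+\frac{2N\alpha}{3\pi}\log_+\frac1{|k|+m}},$$
for $k\in[-\pi,\pi]^4$. The Fourier transform of forms on $\bT_n$ is taken to be unitary.

\begin{theorem}[Landau's formula]\label{thm_charge}
Let $N\geq1$. There exist an odd integer $L$ and positive constants $\bar m<1/e$, $c_0$, $\tau\leq c_0/10$ and $C$ with the following property. Assume that
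\begin{equation}\label{regime}
0<m\leq\bar m,\qquad 0<\alpha\log(1/m)\leq\tau,
\end{equation}
and let $n\geq e^{1/\alpha}$ be a power of $L$. Then there is a real number $m_*=m_*(\alpha,m,n)$ with $|m_*-m|\leq C\alpha$ such that, whenever
\begin{equation}\label{bare}
|m_0-m_*|\leq\alpha m^4,\qquad e^{-c_0/\alpha}\leq\eta\leq\alpha m^4,
\end{equation}
one has, for every real 2-form $f$ on $\bT_n$,
\begin{equation}\label{covariance}
-C\alpha^3\log\frac1m\,\|f\|_2^2\leq\E_\mu\langle F,f\rangle^2-\langle f,\cC_mf\rangle\leq C\alpha^3\log\frac1m\,\|f\|_2^2+e^{-c_0/\alpha}\|f\|_1^2
\end{equation}
and
\begin{equation}\label{gaussian}
\Big|\E_\mu e^{i\langle F,f\rangle/\sqrt\alpha}-e^{-\langle f,\cC_mf\rangle/(2\alpha)}\Big|\leq C\sqrt\alpha\,\|f\|_2+e^{-c_0/\alpha}\|f\|_1.
\end{equation}
Moreover,
\begin{equation}\label{running}
\Big|\langle f,\cC_mf\rangle-4\pi\sum_k\alpha(k)\,|\widehat{\bP f}(k)|^2\Big|\leq C\alpha^2\|f\|_2^2.
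\end{equation}
\end{theorem}

The proof is given in Section \ref{proof_charge}. The constants are such that the range of $\eta$ in \eqref{bare} is not empty.

Without fermions the covariance of $F$ is $4\pi\alpha\bP$. So $\alpha(k)$ is the coupling observed at momentum $k$. For $|k|\leq m$ it equals the right side of \eqref{landau} up to $O(\alpha^2)$. If $\alpha\log(1/m)$ is kept fixed, then $\alpha-\alpha(k)$ is of order $\alpha$ there, much larger than this error.

If $f$ is supported in a cube of side $e^{c_0/(5\alpha)}$, the last term of \eqref{covariance} is negligible. Since $1/m\leq e^{c_0/(10\alpha)}$, this side is exponentially many Compton lengths. The lower bound in \eqref{covariance} needs no such restriction. It holds down to the smallest non-zero momentum of the torus, which excludes a photon mass.

\subsection{Mass and wavefunction renormalization}
The electron propagator is not gauge invariant, so we average the electron field covariantly over blocks. For $X\in\Z^4$, let $B(X)$ be the cube of side $L$ centered at $LX$. For neighbors $X,X'$ and for $x\in B(X)$, we define
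\begin{align*}
A^+(X,X')&=L^{-4}\sum_{y\in B(X)}A\big(y,y+L(X'-X)\big),\\
Q_A(X,x)&=L^{-2}\exp\Big(iL^{-4}\sum_{y\in B(X)}A(y,x)\Big),
\end{align*}
and $Q_A(X,x)=0$ for $x\notin B(X)$. Then $Q_AQ_A^*=1$. Under a gauge transformation $A\to A+d\lambda$,
\begin{equation}\label{gauge}
[u]_A\to e^{-i\lambda}[u]_Ae^{i\lambda},\qquad A^+\to A^++d\lambda^+,\qquad Q_A\to e^{-i\lambda^+}Q_Ae^{i\lambda},
\end{equation}
where $\lambda^+(X)$ is the mean of $\lambda$ over $B(X)$.

We set $A_0=A$, $A_{j+1}=A_j^+$, $F_j=dA_j$ and $Q_j=Q_{A_j}$. The field $A_j$ has period $n_j=L^{-j}n$. Let $J\geq1$ be defined by
$$\bar m<L^Jm\leq L\bar m.$$
The operator $\cQ=Q_{J-1}\cdots Q_0$ averages over cubes whose side is comparable to $1/m$. The gauge invariant electron propagator at this scale is
$$S(X,Y)=L^{-J}e^{-iA_J(X,Y)}\,(\cQ\,\bD^{-1}\cQ^*)(X,Y).$$
Let $S^0_m$ be the same kernel on $\Z^4$, with $A=0$ and with $\bD$ replaced by $D_0+m$. It is the lattice version of the continuum propagator $(\gamma\cdot\partial+L^Jm)^{-1}$ averaged over two unit cubes, and it is of order one.

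\begin{theorem}[The physical mass]\label{thm_mass}
Under the assumptions of Theorem \ref{thm_charge}, there is a constant $Z_2>0$ with $|\log Z_2|\leq C\alpha\log(1/m)$ such that
\begin{equation}\label{electron}
\E_\mu\big|Z_2^{-1}S(X,Y)-S^0_m(X,Y)\big|^2\leq C\alpha\qquad\text{for } 0<|X-Y|\leq n_J/2.
\end{equation}
\end{theorem}

The proof is given in Section \ref{proof_mass}.

\subsection{The continuum limit and the renormalization problem}\label{sec_ren}

\begin{theorem}[Continuum limit]\label{thm_limit}
Consider a sequence of parameters as in Theorem \ref{thm_charge}, with $m\to0$ and $\alpha\log(1/m)\to t\in[0,\tau]$. Let $g$ be a real smooth 2-form with compact support in $\R^4$, let $0<s\leq2$, and put $f(x)=m^{2s}g(m^sx)$. Then $\langle F,f\rangle/\sqrt{4\pi\alpha}$ converges in law to a centered Gaussian variable with variance
$$\frac{\|\bP g\|_{L^2}^2}{1+\frac{2N}{3\pi}\,t\min(s,1)},$$
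where $\bP$ is now the projector onto closed forms in $L^2(\R^4)$.
\end{theorem}

\begin{proof}
We have $\alpha\to0$ and $nm^s\to\infty$. The norm $\|f\|_2$ stays bounded and $\|f\|_1\leq Cm^{-4}$, so the right side of \eqref{gaussian} tends to zero. After the change of variable $k=m^sp$, the sum in \eqref{running} is a Riemann sum, with uniformly small tails because $g$ is smooth. For $p\neq0$ we have $\alpha(m^sp)/\alpha\to(1+\frac{2N}{3\pi}t\min(s,1))^{-1}$, which gives the result.
\end{proof}

The case $s=1$ is the continuum limit at fixed physical mass. The three renormalizations discussed in \cite[Section 2.5]{HLSo} are thus carried out in the regime \eqref{regime}, by $m_*$, $Z_2$ and $Z_3$. There is no upper bound on $n$. The number $m_*$ may depend on $n$, but it is bounded. By the tolerance in \eqref{bare}, the same bare parameters can therefore be used along a sequence of volumes tending to infinity.

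Several questions remain open. Our $\tau$ is small and we have not computed it, so we neither reach the Landau pole nor prove triviality at fixed $\alpha$. The mass $m$ is identified through \eqref{electron}, not as the bottom of an energy spectrum. Finally, our cut-off is a Euclidean lattice. Its gauge invariance is essential to the proof, which does not apply to the sharp momentum cut-off of \cite{HLSo}.

\section{Proofs}\label{sec_proofs}

\subsection{Preliminaries}
We write $C_*,c_*$ for positive constants which do not depend on $L$. The constants $C,c$ may depend on $N$, on $L$ and on auxiliary constants fixed earlier. No constant depends on $\alpha,m,n,j$ or on the fields. The number $\tau$ is chosen last. Since $L\bar m$ will be less than 1, \eqref{regime} gives
\begin{equation}\label{small}
\alpha\leq\tau,\qquad \alpha J\leq\tau,\qquad L^J\leq1/m\leq e^{\tau/\alpha}.
\end{equation}

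We use three classical inequalities \cite{BL,Tal,OV}; see also \cite{BGL}. Let $d\nu=e^{-W}dF$ be a probability measure on a Euclidean space, with $W''\geq1/(8\pi\alpha)$. Then, for every Lipschitz function $g$ and every $t\geq0$,
\begin{align}
\operatorname{Var}_\nu g&\leq8\pi\alpha\,\E_\nu|\nabla g|^2,\label{poincare}\\
\nu\big(g>\E_\nu g+t\,\|\nabla g\|_\infty\big)&\leq e^{-t^2/(16\pi\alpha)}.\label{concentration}
\end{align}
Moreover, for every probability measure $\nu'$, there is a coupling $(F,F')$ of $\nu$ and $\nu'$ with
\begin{equation}\label{talagrand}
\E\|F-F'\|_2^2\leq16\pi\alpha\,\Ent(\nu'|\nu),\qquad \Ent(\nu'|\nu)=\E_{\nu'}\log\frac{d\nu'}{d\nu}.
\end{equation}
If $\nu$ and $\nu'$ are translation-invariant measures on $\cF_n$, we average the coupling to make it translation invariant too. For such measures $\E F=0$, since a constant exact form on the torus vanishes.

The next lemma is the usual one-loop computation.

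\begin{lemma}\label{one_loop}
On the forms of $\cF_n$ with momentum $k$, one has $\Pi_m=\frac1{6\pi^2}\log_+\frac1{|k|+m}+O(1)$, uniformly in $k$, $n$ and $0<m\leq1$.
\end{lemma}

\begin{proof}
Write $f=da$ with $a\perp\ker d$, and take the Fourier transform of $a$ with respect to the midpoints of the bonds. Then $\sum_\mu\sin(k_\mu/2)\widehat a_\mu=0$ and $|\widehat f|^2=4\sum_\mu\sin^2(k_\mu/2)|\widehat a|^2$. Let $G=(\widehat D_0+m)^{-1}$. As a quadratic form in $\widehat a(k)$, the Hessian has the matrix
\begin{gather*}
\int_{[-\pi,\pi]^4}\big(I_{\mu\nu}(p,k)-I_{\mu\nu}(p,0)\big)\frac{dp}{(2\pi)^4},\\
I_{\mu\nu}(p,k)=\tr\big[G(p+\tfrac k2)\,\partial_\mu\widehat D_0(p)\,G(p-\tfrac k2)\,\partial_\nu\widehat D_0(p)\big].
\end{gather*}
The subtracted term comes from the second variation of $[D_0]_A$, after an integration by parts. Conjugation by $\gamma_5$ gives $I(-p,-k)=I(p,k)$, so we may replace $I$ by its even part in $k$.

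We have $|\partial^rG(p)|\leq C(|p|+m)^{-1-r}$. Let $\varrho=|k|+m$. The region $|p|\leq2\varrho$ contributes $O(|k|^2)$. This follows from the Cauchy-Schwarz inequality if $|k|\geq m$, and from Taylor's formula if $|k|\leq m$. For $|p|\geq2\varrho$, the integrand is
$$I^{(2)}(p,k)+O\big(|k|^2(\varrho|p|^{-5}+|p|^{-3})\big).$$
Here $I^{(2)}$ is the term of order two in $k$ of the expression $I$ with $\widehat D_0+m$ replaced by $i\gamma\cdot p$. It is homogeneous of degree $-4$ in $p$. For $|p|=1$ and $a\in\R^4$,
$$a\cdot I^{(2)}a=|a|^2|k|^2-2(a\cdot k)^2+4\big(2(p\cdot a)^2-|a|^2\big)\big((p\cdot k)^2-|k|^2/2\big).$$
The mean of this over the unit sphere is $\frac43(|a|^2|k|^2-(a\cdot k)^2)$, and the sphere has area $2\pi^2$. The matrix is therefore $\frac1{6\pi^2}\log_+(1/\varrho)(|k|^2\delta_{\mu\nu}-k_\mu k_\nu)+O(|k|^2)$. Since $2\sin(k_\mu/2)=k_\mu+O(|k|^3)$, the lemma follows.
\end{proof}

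We next study the block transformation at $A=0$, where we write $Q$ for $Q_A$. Let $D^m_0=D_0+m$ and
\begin{equation}\label{free_flow}
D^m_{j+1}=\big(1+Q(LD^m_j)^{-1}Q^*\big)^{-1}=1-Q(LD_j^m+Q^*Q)^{-1}Q^*.
\end{equation}
We write $D_j$ when $m=0$; the first formula is then read on symbols at $p\neq0$. The derivative of the map \eqref{free_flow} at $D_j$ is
$$\cT_ju=L^{-3}\,\bar h\,u\,h,\qquad h=L^2(LD_j+Q^*Q)^{-1}Q^*,\quad \bar h=L^2Q(LD_j+Q^*Q)^{-1}.$$
Bounds of the following kind go back to \cite{BOS1}. We give a proof because we need constants independent of $L$.

\begin{lemma}\label{free}
For all $j\geq0$ and all odd $L\geq3$:
\begin{enumerate}
\item $|D_j(x)|\leq C_*e^{-c_*|x|}$, $\widehat D_j(p)=i\gamma\cdot p+O(|p|^2)$ and $\Re(LD_j+Q^*Q)\geq c_*/L$.
\item If $L^jm\leq c_*$, then $|D^m_j(x)-D_j(x)|\leq C_*L^jm\,e^{-c_*|x|}$ and $\Re D_j^m\geq c_*(L^jm)^2$.
\item $|h(x,X)|+|\bar h(X,x)|\leq C_*e^{-c_*|x/L-X|}$. For translation-invariant $u$,
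\begin{equation}\label{T_symbol}
\widehat{\cT_ju}(p)=L\sum_l\bar h_l(p)\,\widehat u(k_l/L)\,h_l(p),\qquad k_l=p+2\pi l,
\end{equation}
where $l\in\Z^4$, $|l_\mu|<L/2$. The matrices $h_l,\bar h_l$ equal $\delta_{l0}$ at $p=0$. They are analytic in the complex $c_*$-neighborhood of $[-\pi,\pi]^4$, and bounded there by $C_*(1+|l|)^{-1}\prod_\mu(1+|l_\mu|)^{-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Say that $D$ is \emph{regular} with constant $C_0$ if $\widehat D$ is analytic and bounded by $C_0$ for $|{\rm Im}\,p|\leq1/C_0$, if $\widehat D(p)=i\gamma\cdot p+O(|p|^2)$, and if
$$\Re\widehat D(p)\geq|p|^2/C_0,\qquad|\widehat D(p)^{-1}|\leq C_0/|p|\qquad\text{on }[-\pi,\pi]^4\setminus\{0\}.$$
The operator $D_0$ is regular. Let $D$ be regular, and consider one transformation
$$D'=\big(a+Q(\ell D+s)^{-1}Q^*\big)^{-1}$$
with blocks of any odd side $\ell$, with $1\leq a\leq2$ and $s$ small. In this paragraph the constants depend only on $C_0$. With
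$$\Sigma(k)=\ell\widehat D(k/\ell)+s,\qquad \phi(k)=\prod_\mu\frac{\sin(k_\mu/2)}{\ell\sin(k_\mu/2\ell)},$$
we have
$$\widehat D'(p)^{-1}=\phi(p)^2\Sigma(p)^{-1}+\Psi(p),\qquad\Psi(p)=a+\sum_{l\neq0}\phi(k_l)^2\Sigma(k_l)^{-1}.$$
The gradient of $\Sigma$ is bounded. Hence, for $(p,s)$ in a fixed complex neighborhood of $[-\pi,\pi]^4\times\{0\}$, we have $|\Sigma(k_l)^{-1}|\leq C/|l|$ when $l\neq0$. There we also have $|\phi(k_l)|\leq C\prod_\mu(1+|l_\mu|)^{-1}$ and $|\phi(p)|\geq c$. So $\Psi$ and $\Omega=\phi^2+\Psi\Sigma$ are analytic and bounded, and $\widehat D'=\Sigma\,\Omega^{-1}$. For real $p\neq0$ and $s\geq0$ we have $\Re\widehat D'^{-1}\geq1$. It follows that $\widehat D'$ is bounded and that
\begin{equation}\label{accretive}
\Re\widehat D'\geq\widehat D'^*\widehat D'.
\end{equation}
Then $\Omega^{-1}=\phi^{-2}(1-\Psi\widehat D')$ is bounded for real $p$ and $s=0$. By Cauchy's estimate, it stays bounded in a smaller complex neighborhood. For $s=0$ we have $\Omega(0)=1$ and $|\widehat D'(p)^{-1}|\leq C/|p|$. Together with \eqref{accretive}, this shows that $D'$ is regular.

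Now $j\geq1$ steps of \eqref{free_flow} amount to one such transformation of $D_0$, with $\ell=L^j$, $s=L^jm$ and $a=1+L^{-1}+\dots+L^{1-j}$. So the $D_j$ are regular with a common constant. The Poincar\'e inequality on each block gives $\Re D_j\geq c_*L^{-2}(1-Q^*Q)$, which proves (1). Assertion (2) follows from the analyticity in $s$, from \eqref{accretive} and from $\|D'^{-1}\|\leq2+1/s$.

For (3), take $D=D_j$, $\ell=L$, $a=1$ and $s=0$. Since $h=L^2(LD_j)^{-1}Q^*D_{j+1}$,
$$h(x,X)=\int_{[-\pi,\pi]^4}\sum_lh_l(p)\,e^{ik_l\cdot(x/L-X)}\frac{dp}{(2\pi)^4},\qquad h_l=\phi(k_l)\Sigma(k_l)^{-1}\widehat D'.$$
In the same way $\bar h_l=\phi(k_l)\widehat D'\Sigma(k_l)^{-1}$. For $l=0$ these are $\phi^{-1}(1-\Psi\widehat D')$ and $\phi^{-1}(1-\widehat D'\Psi)$. The stated bounds on $h_l,\bar h_l$ follow, and they are summable in $l$. The integrand is periodic in $p$, so a shift of the contour gives the decay.
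\end{proof}

We measure kernels and 2-forms near a site $x$ by
$$|u|_x=\sup_y\omega(x-y)|u(x,y)|,\qquad |F|_x^2=\sum_{\text{plaquettes }P\ni x}F(P)^2,$$
where
$$\omega(x)=(1+|x|)^8e^{\kappa|x|},\qquad\kappa=\kappa_0/L.$$
The constant $\kappa_0>0$ is small and independent of $L$. For translation-invariant $u$ we write $\|u\|_\omega=|u|_0$.

\begin{lemma}\label{linear}
One has
\begin{equation}\label{T_bound}
|\cT_ju|_X\leq C_*L^{-3}\sum_xe^{-c_*|x/L-X|}|u|_x.
\end{equation}
If $u$ is translation invariant, then $\widehat{\cT_ju}(0)=L\widehat u(0)$. If moreover $\widehat u(p)=O(|p|^2)$, then $\widehat{\cT_ju}(p)=O(|p|^2)$ and $\|\cT_ju\|_\omega\leq C_*L^{-1}\|u\|_\omega$.
\end{lemma}

\begin{proof}
We use $\omega(X-Y)\leq\omega(X-x/L)\,\omega((x-y)/L)\,\omega(y/L-Y)$. The outer factors are absorbed by half of the decay of $\bar h$ and $h$. Since $\omega(z/L)/\omega(z)\leq C_*((1+|z|)^{-8}+L^{-8})$, the sum over $y$ is bounded by $C_*$. This gives \eqref{T_bound}.

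The behavior at $p=0$ is read from \eqref{T_symbol}. If $\widehat u(p)=O(|p|^2)$, Taylor's formula gives $|\widehat u(k/L)|\leq C_*L^{-2}|k|^2\|u\|_\omega$ when $\max_\mu|{\rm Im}\,k_\mu|\leq\kappa_0$. By \eqref{T_symbol}, $\widehat{\cT_ju}$ is bounded by $C_*L^{-1}\|u\|_\omega$ in this strip. Its kernel is therefore bounded by $C_*L^{-1}\|u\|_\omega e^{-\kappa_0|x|}$.
\end{proof}

\subsection{A truncated renormalization group}\label{sec_rg}
From now on $L$ is a fixed odd integer, large compared with the constants $C_*$. We also fix a smooth function $\theta$ with values in $[0,1]$, equal to 1 on $[0,1]$ and to 0 on $[4,\infty)$.

Let $\xi$ be a list consisting of a closed 2-form, a kernel and possibly a real number. We let $|\xi|_x$ be the sum of their sizes at $x$, and set
$$\langle\xi\rangle^\beta_X=\sum_xe^{-\beta|x-LX|}|\xi|_x.$$
A family of smooth functions $\Phi_X(\xi)$ is called \emph{$\beta$-local} if
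\begin{equation}\label{local}
\big|d^r\Phi_X(\xi)(\sigma_1,\dots,\sigma_r)\big|\leq C\prod_{i=1}^r\langle\sigma_i\rangle_X^\beta,\qquad0\leq r\leq4,
\end{equation}
uniformly in $\xi$ and $X$. A kernel $\Phi(\xi)(X,Y)$ is called $\beta$-local if $\omega(X-Y)^2\Phi(X,Y)$ satisfies \eqref{local} uniformly in $Y$.

Our first task is to define one block transformation for gauge fields of any size. To do so we add a mass $\Theta(F)$, acting as a multiplication operator, where $F$ is not small.

\begin{lemma}\label{one_step}
There are $\epsilon_0>0$ and a function
\begin{equation}\label{Theta}
\Theta(F)(x)=\lambda\Big(1-\theta\Big(\delta^{-2}\sum_{|y-x|\leq R}|F|_y^2\Big)\Big),
\end{equation}
with $\lambda,\delta,R>0$ independent of $j$, such that the following holds for all $A$ and all kernels $w$ with $\sup_x|w|_x\leq\epsilon_0$. The operator
\begin{equation}\label{def_M}
M=L\big[D_j+\Theta(F)+w\big]_A+Q_A^*Q_A
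\end{equation}
on $\ell^2(\Z^4,\mathbb C^4)$ satisfies $\Re M\geq c$, and the kernels of $M^{-1}$ and $\log M$ are bounded by $Ce^{-c|x-y|}$. The kernel $\cS_j$ and the functions $v_{j,X}$ defined by
$$[\cS_j]_{A^+}=1-Q_AM^{-1}Q_A^*,\qquad v_{j,X}=-\Re\sum_{x\in B(X)}\tr(\log M)(x,x)$$
depend only on $(F,w)$. They are $\beta$-local with $\beta=\kappa/L$.
\end{lemma}

\begin{proof}
{\it Positivity.} Let $T_A=L[D_j]_A+Q_A^*Q_A$. By Lemma \ref{free}, $\Re T_0\geq4g$ with $g=c_*/L$. Let $\varphi_y$, $y\in\Z^4$, be the translates of the $\ell^2$-normalized indicator function of a cube of side $R_0$. Then $\sum_y\varphi_y(x)\varphi_y(x')=1+O(|x-x'|/R_0)$. For $R_0$ large, uniformly in $A$,
$$\Big\|T_A-\sum_y\varphi_yT_A\varphi_y\Big\|\leq g/2.$$
Enlarge the cube of $\varphi_y$ by $L$ on every side. If $|F(P)|\leq2\delta$ on the enlarged cube, then $A$ is gauge equivalent there to a field bounded by $C\delta$. For $\delta$ small, this gives $\Re\varphi_yT_A\varphi_y\geq\frac72g\,\varphi_y^2$. Otherwise $\Theta=\lambda$ on the support of $\varphi_y$, provided $R\geq4(R_0+2L)$. We take $\lambda\geq\sup\|T_A\|+4g$ and obtain $\Re T_A+\Theta\geq3g$. Hence $\Re M\geq2g$ if $\epsilon_0$ is small.

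{\it Decay.} We use the argument of Combes and Thomas \cite{CT}. Let $\psi$ be a bounded real function with Lipschitz constant $10\beta\leq\kappa$. By Schur's test, $\|e^\psi Me^{-\psi}-M\|\leq C_*L\beta=C_*\kappa_0/L$. This is less than $g$ for $\kappa_0$ small. Therefore
$$|(M+t)^{-1}(x,y)|\leq C(1+t)^{-1}e^{-10\beta|x-y|},\qquad t\geq0.$$
The formula $\log M=\int_0^\infty(1+t)^{-1}(M-1)(M+t)^{-1}dt$ gives the bound on $\log M$.

{\it Locality.} By \eqref{gauge}, $\cS_j$ and $v_{j,X}$ are gauge invariant. Fix $X$ and directions $\sigma_i=(f_i,\dot w_i)$. We may represent $f_i$ by its potential $a_i$ in the axial gauge centered at $LX$. The value of $a_i$ on a bond at distance $\mathsf d$ from $LX$ is a signed sum of $f_i$ over distinct plaquettes within distance $\mathsf d+C$. It is thus bounded by $Ce^{\beta\mathsf d}\langle\sigma_i\rangle^\beta_X$.

By Leibniz's rule, a derivative of order $r\leq4$ of $\cS_j(X,Y)$ is a finite sum of products of $M^{-1}$ and of derivatives of $M$, $Q_A$, $Q_A^*$ and $e^{-iA^+(X,Y)}$. Write such a product as a sum over its intermediate points, whose number is bounded. Let $\mathsf d$ be the length of the polygonal line joining $LX$ to $LY$ through these points. All the bonds and plaquettes involved lie within distance $\mathsf d+C$ of $LX$. So the summand is bounded by
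$$Ce^{-10\beta\mathsf d}\prod_{i=1}^r(1+\mathsf d)e^{\beta\mathsf d}\langle\sigma_i\rangle_X^\beta.$$
Since $\omega(X-Y)^2\leq(1+\mathsf d)^{16}e^{2\beta\mathsf d}$, the sum over the points converges and gives \eqref{local}. The same argument applies to $v_{j,X}$. Its derivatives contain at least two factors $(M+t)^{-1}$, so the integral over $t$ converges.
\end{proof}

We now truncate the deviation from the free operator. For $0<\epsilon\leq\epsilon_0/2$ and an arbitrary kernel $u$, let
\begin{gather*}
\chi_\epsilon(u)(x,y)=\theta\big(\epsilon^{-2}\omega(x-y)^2|u(x,y)|^2\big)\,u(x,y),\qquad
q_x(F)^2=\sum_ye^{-\beta|x-y|}|F|_y^2,\\
w(F,u)(x,y)=\theta\big(\epsilon^{-2}q_x(F)^2\big)\,\chi_\epsilon(u)(x,y).
\end{gather*}
Then $|w(F,u)|_x\leq2\epsilon$. With $F^+=dA^+$ and $|\zeta|\leq1/2$, our transformation is
\begin{equation}\label{def_R}
\fbox{$\displaystyle\cR_j(F,u,\zeta)=(1+\zeta)\,\cS_j\big(F,w(F,u)\big)-D_{j+1}-\Theta(F^+).$}
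\end{equation}
The parameter $\zeta$ will produce the wavefunction renormalization.

\begin{lemma}\label{contraction}
For $\epsilon$ small enough, $\cR_j$ and $v_{j,X}(F,w(F,u))$ are $(\beta/5)$-local. Moreover, for all $j$ and all $(F,u,\zeta)$,
$$|\partial_u\cR_j\,\dot u|_X\leq\sum_xK(X,x)|\dot u|_x,$$
where $K\geq0$ is a fixed function of $x-LX$ with
\begin{equation}\label{K_sums}
\sum_xK(X,x)\leq\frac{L^2}2,\qquad\sum_XK(X,x)\leq\frac1{2L^2}.
\end{equation}
In particular, $K$ has norm at most $1/2$ on $\ell^1$ and on $\ell^2$.
\end{lemma}

\begin{proof}
In directions $\sigma_i=(f_i,\dot u_i)$ we have $|d^rw|_x\leq C\prod_i(q_x(f_i)+|\dot u_i|_x)$. Each factor is at most $Ce^{\beta|x-LX|/5}\langle\sigma_i\rangle_X^{\beta/5}$. Locality follows from Lemma \ref{one_step} and the chain rule.

Let $\dot w=\partial_uw\,\dot u$. Then $|\dot w|_x\leq C_*|\dot u|_x$, and $|\dot w|_x=0$ unless $q_x(F)\leq2\epsilon$. In the rest of this proof the constants do not depend on $\epsilon$. We have $\partial_w\cS_j(0,0)=\cT_j$, so Lemma \ref{one_step} with $r=1,2$ gives
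$$\big|(\partial_w\cS_j(F,w)-\cT_j)\dot w\big|_X\leq C\min\big\{1,\langle(F,w)\rangle^\beta_X\big\}\sum_xe^{-\beta|x-LX|}|\dot w|_x.$$
If $q_x(F)\leq2\epsilon$, the Cauchy-Schwarz inequality gives $\langle(F,w)\rangle_X^\beta\leq C\epsilon\,e^{\beta|x-LX|}$. Using $\min\{1,t\}\leq\sqrt t$ and \eqref{T_bound}, we may take
$$K(X,x)=C_*L^{-3}e^{-c_*|x/L-X|}+C\sqrt\epsilon\,e^{-\beta|x-LX|/2}.$$
The two sums in \eqref{K_sums} are at most $C_*L+C\sqrt\epsilon$ and $C_*L^{-3}+C\sqrt\epsilon$. Since $L$ is large, it suffices to take $\epsilon$ small.
\end{proof}

We fix such an $\epsilon$, and put
$$u_j^0=D^m_j-D_j,\qquad 0\leq j\leq J.$$
By Lemma \ref{free}, $\|u^0_j\|_\omega\leq C\bar m$. We take $\bar m$ so small that this is less than $\epsilon/2$. One more condition on $\bar m$, involving only the constants introduced so far, will appear in Step 1 of Section \ref{proof_charge}.

At the last scale the mass plays the role of $Q_A^*Q_A$, because $\Re D_J^m\geq c_*\bar m^2$. Repeating the proof of Lemma \ref{one_step} with $T_A=[D^m_J]_A$, we obtain $\epsilon'>0$ and a function $\Theta'$ of the form \eqref{Theta} such that
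\begin{equation}\label{def_MJ}
M=\big[D_J^m+\Theta'(F)+w\big]_A,\qquad\sup_x|w|_x\leq2\epsilon',
\end{equation}
has the same positivity and decay properties. The functions
$$v_{J,X}=-\Re\tr(\log M)(X,X)\qquad\text{and}\qquad e^{-iA(X,Y)}M^{-1}(X,Y)$$
satisfy \eqref{local} uniformly in $Y$, with some positive rate and with $X$ in place of $LX$. Below, $\langle\cdot\rangle_X$ refers to the smallest of the rates obtained.

Take a bare mass matrix $\gm=m_0+i\eta\gamma_5$, with $|m_0|\leq1$ and $0\leq\eta\leq1/2$, and numbers $\zeta_0,\dots,\zeta_{J-1}\in[-\frac12,\frac12]$. For $F\in\cF_n$, the \emph{truncated flow} is
\begin{equation}\label{flow}
u_0=\gm-\Theta(F),\qquad u_{j+1}=\cR_j(\xi_j),\qquad \xi_j=(F_j,u_j,\zeta_j),
\end{equation}
with $\zeta_J=0$. For $j<J$, let $M_j$ be \eqref{def_M} with the field $A_j$ and with $w_j=w(F_j,u_j)$. Let $M_J$ be \eqref{def_MJ} with the field $A_J$ and with $w_J=\chi_{\epsilon'}(u_J+\Theta(F_J)-u_J^0)$. From now on $v_{j,X}$ is regarded as a function of $\xi_j$. The \emph{truncated action} is
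$$V(F)=\sum_{j=0}^J\sum_Xv_{j,X}(\xi_j),$$
where $X$ runs over one period. When $F=0$, $\gm=m$ and all $\zeta_j$ vanish, the flow is $\xi_j^0=(0,u_j^0,0)$.

\begin{lemma}\label{lipschitz}
There are kernels $K_j\geq0$, with row sums at most $CL^{2j}$ and column sums at most $CL^{-2j}$, such that for all $F,F'\in\cF_n$
\begin{equation}\label{lip}
q_x(F_j-F_j')+\sup_y\omega(x-y)^2\big|u_j(F)(x,y)-u_j(F')(x,y)\big|\leq\sum_zK_j(x,z)|F-F'|_z.
\end{equation}
In particular, the left side is at most $C\|F-F'\|_2$.
\end{lemma}

\begin{proof}
The value of $F^+$ on a plaquette is the average over a block of the fluxes of $F$ through $L\times L$ squares. So $F\mapsto F_j$ has a non-negative matrix, with row sums $L^{2j}$ and column sums $L^{-2j}$. This treats the first term. The derivative $\dot u_j$ of $u_j$ in a direction $f$ satisfies
$$|\dot u_{j+1}|_X\leq\sum_xK(X,x)|\dot u_j|_x+C\langle f_j\rangle_X.$$
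By \eqref{K_sums} and a geometric series, $|\dot u_j|_x$ is bounded by a kernel of the stated type applied to $|f|$. Locality in the last step improves the weight from $\omega$ to $\omega^2$. We then integrate from $F'$ to $F$. The last assertion is Schur's test.
\end{proof}

We now compare $V$ with the true determinant. Let
$$s_j(x)=q_x(F_j)+|u_j-u_j^0|_x.$$
The operators removed by the truncations are
$$\Delta_j=[u_j-w_j]_{A_j}\quad(j<J),\qquad\Delta_J=\big[u_J+\Theta(F_J)-u_J^0-\Theta'(F_J)-w_J\big]_{A_J}.$$
They are bounded by $C$, by \eqref{local} with $r=0$. We fix $\epsilon_1>0$ so small that row $x$ of $\Delta_j$ vanishes whenever $s_j(x)\leq\epsilon_1$. We count the remaining sites with
$$\cN_t(F)=\#\big\{(j,x)\ :\ 0\leq j\leq J,\ x\in\bT_{n_j},\ s_j(x)>t\epsilon_1\big\}.$$

\begin{lemma}\label{determinant}
Let $\eta>0$. There is a number $V_0$, independent of $F$, such that
\begin{equation}\label{det_bound}
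-C\log(1/\eta)\,\cN_1(F)-C\leq\log|\det\bD|+V(F)-V_0\leq CJ\,\cN_1(F)+C.
\end{equation}
Moreover, for all $F,F'\in\cF_n$,
\begin{equation}\label{counting}
\cN_{1/2}(F)\leq\cN_{1/4}(F')+C\|F-F'\|_2^2.
\end{equation}
\end{lemma}

\begin{proof}
On $\bigoplus_{j=0}^J\ell^2(\bT_{n_j},\mathbb C^4)$, define the triangular operator
$$(E\psi)_0=\psi_0,\qquad(E\psi)_{j+1}=(1+\zeta_j)^{1/2}\psi_{j+1}-L^{-1/2}Q_j\psi_j,$$
and set
\begin{equation}\label{extended}
\cD=E^*(\bD\oplus1\oplus\dots\oplus1)E,\qquad\widetilde\cD=\cD-\Delta,\qquad\Delta=\Delta_0\oplus\dots\oplus\Delta_J.
\end{equation}
Then $\det\cD$ is a constant multiple of $\det\bD$. Since $\|E^{-1}\|\leq C$, \eqref{eta_bound} gives $\|\cD^{-1}\|\leq C/\eta$.

The matrix $\widetilde\cD$ is block tridiagonal, and we eliminate $\psi_0,\psi_1,\dots$ in this order. The first pivot is $\bD-\Delta_0+L^{-1}Q_0^*Q_0=M_0/L$. If the $j$th pivot is $M_j/L$, then the next one is
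$$(1+\zeta_j)(1-Q_jM_j^{-1}Q_j^*)-\Delta_{j+1}+L^{-1}Q_{j+1}^*Q_{j+1},$$
without the last term if $j+1=J$. By \eqref{def_R}, the first term equals $[D_{j+1}+\Theta(F_{j+1})+u_{j+1}]_{A_{j+1}}$. The pivots are therefore $M_0/L,\dots,M_{J-1}/L$ and $M_J$. It follows that
\begin{equation}\label{pivots}
\det\widetilde\cD={\rm const}\prod_{j=0}^J\det M_j,\qquad\|\widetilde\cD^{-1}\|\leq C^J,\qquad(\widetilde\cD^{-1})_{JJ}=M_J^{-1}.
\end{equation}
On the torus, $\log|\det M_j|$ is the sum of $\Re\tr(\log M_j)(x,x+z)$ over $x\in\bT_{n_j}$ and $z\in n_j\Z^4$. The terms $z=0$ give $-\sum_Xv_{j,X}$. The others give $O(n_j^4e^{-cn_j})$, whose sum over $j$ is bounded. Finally, $\Delta$ has rank at most $4\cN_1$, so
$$\frac{|\det\cD|}{|\det\widetilde\cD|}\leq\big(1+\|\widetilde\cD^{-1}\Delta\|\big)^{4\cN_1},\qquad
\frac{|\det\widetilde\cD|}{|\det\cD|}\leq\big(1+\|\cD^{-1}\Delta\|\big)^{4\cN_1}.$$
This proves \eqref{det_bound}.

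For \eqref{counting}, let $g(z)=|F-F'|_z$. By \eqref{lip}, it suffices to count the pairs $(j,x)$ with $(K_jg)(x)>\epsilon_1/4$. We split $g$ at a height depending on the scale, as in Cwikel's argument \cite{Cw}. For $c$ small, the values $g\leq cL^{-2j}$ contribute at most $\epsilon_1/8$ to $K_jg$. By Markov's inequality, the number of pairs is then at most
\[
C\sum_j L^{-2j}\sum_zg(z)\,{\bf 1}\{g(z)>cL^{-2j}\}\leq C\sum_zg(z)^2.\qedhere
\]
\end{proof}

It is essential that \eqref{counting} contains no factor $J$. Our last lemma concerns the Hessian of $V$, viewed as an operator on $\cF_n$.

\begin{lemma}\label{hessian}
For all $F$, one has $\|V''(F)\|\leq CJ$. If $F$ is random and
\begin{equation}\label{moments}
|\E\xi_j-\xi_j^0|_x+\E|\xi_j-\xi_j^0|_x^2\leq a\qquad\text{for all $j$ and $x$},
\end{equation}
then, for every non-random $f\in\cF_n$,
$$\|\E V''-\Pi_m\|\leq CJa,\qquad\E\|(V''-\Pi_m)f\|_2^2\leq CJ^2a\|f\|_2^2.$$
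\end{lemma}

\begin{proof}
Take two directions $f,f'\in\cF_n$. Put $\dot\xi_j=(f_j,\dot u_j,0)$ and define $\dot\xi_j'$ in the same way. Differentiating \eqref{flow} gives
\begin{equation}\label{derivatives}
\begin{aligned}
\dot u_0&=-d\Theta(F_0)f,&\dot u_{j+1}&=d\cR_j(\xi_j)\dot\xi_j,\\
\ddot u_0&=-d^2\Theta(F_0)(f,f'),\quad&\ddot u_{j+1}&=\partial_u\cR_j(\xi_j)\ddot u_j+d^2\cR_j(\xi_j)(\dot\xi_j,\dot\xi_j').
\end{aligned}
\end{equation}
Then $V''(F)=\cH(\xi)$, where
$$\cH(\xi)(f,f')=\sum_{j,X}\Big(\partial_uv_{j,X}(\xi_j)\ddot u_j+d^2v_{j,X}(\xi_j)(\dot\xi_j,\dot\xi_j')\Big).$$
These formulas define $\cH(\xi)$ for every periodic sequence $\xi=(\xi_j)$, whether or not it solves \eqref{flow}. We claim that for $r=0,1,2$ and every direction $\sigma=(\sigma_j)$,
\begin{equation}\label{majorant}
\big|\partial_\sigma^r\cH(\xi)(f,f')\big|\leq\cB_r(|\sigma|;|f|,|f'|),\qquad\cB_r(1;g,g')\leq CJ\|g\|_2\|g'\|_2.
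\end{equation}
Here $\cB_r$ is homogeneous of degree $r$ in the variables $|\sigma_j|_x$, and bilinear in $|f|_x$ and $|f'|_x$. It is a polynomial with non-negative coefficients which do not depend on $\xi$.

To see this, differentiate \eqref{derivatives} up to twice in the direction $\sigma$. This involves at most four derivatives of $\cR_j$. For $z_j=\partial_\sigma^r\dot u_j$, Lemma \ref{contraction} bounds $|z_{j+1}|$ by $K|z_j|$ plus a bounded number of terms $C\langle\sigma_j\rangle^i\langle z\rangle$, where $z$ is $f_j$ or a derivative of $\dot u_j$ of order less than $r$. For $z_j=\partial_\sigma^r\ddot u_j$, it bounds $|z_{j+1}|$ by $K|z_j|$ plus terms of two kinds. The first kind is $C\langle\sigma_j\rangle^i\langle z\rangle$, where $z$ is a derivative of $\ddot u_j$ of order less than $r$. The second is $C\langle\sigma_j\rangle^i\langle z\rangle\langle z'\rangle$, where $z$ and $z'$ are derivatives of $\dot\xi_j$ and $\dot\xi_j'$.

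Turning these inequalities into equalities defines polynomial majorants with non-negative coefficients. Now set all $|\sigma_j|_x$ equal to 1. The map $\langle\cdot\rangle$ is bounded on every $\ell^p$, $K$ contracts $\ell^1$ and $\ell^2$ by $1/2$, and the matrix of $f\mapsto f_j$ is bounded on $\ell^2$. By induction on $r$, the majorant of $\partial^r_\sigma\dot u_j$ has $\ell^2$ norm at most $C\|g\|_2$. That of $\partial^r_\sigma\ddot u_j$ has $\ell^1$ norm at most $C\|g\|_2\|g'\|_2$. Both bounds are uniform in $j$. Since $v_{j,X}$ is local, each scale contributes at most $C\|g\|_2\|g'\|_2$ to $\cB_r(1;g,g')$. This proves \eqref{majorant}, and the case $r=0$ is the first assertion.

Next we show that $\cH(\xi^0)=\Pi_m$. Take $\gm=m$, $\zeta_j=0$ and $F$ near zero. Then $\Delta=0$, and the elimination in the proof of Lemma \ref{determinant} gives $\det([D_0]_A+m)={\rm const}\prod_j\det M_j$. The same identity holds with any quasi-periodic boundary conditions. Averaging its logarithm over the boundary phases gives $V=-\Re\Tr\log([D_0]_A+m)+{\rm const}$, as required.

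Finally, let $\sigma=\xi-\xi^0$. By Taylor's formula and \eqref{moments},
$$|\E\cH(\xi)(f,f')-\cH(\xi^0)(f,f')|\leq a\,\cB_1(1;|f|,|f'|)+a\,\cB_2(1;|f|,|f'|).$$
Also $\|(\cH(\xi)-\cH(\xi^0))f\|_2\leq C\|\cB_1(|\sigma|;|f|,\cdot)\|_2$. By Minkowski's inequality, each component of the last vector has $L^2$ norm at most $\sqrt a$ times the same component of $\cB_1(1;|f|,\cdot)$. We conclude with \eqref{majorant}.
\end{proof}

\subsection{Proof of Theorem \ref{thm_charge}}\label{proof_charge}
Let $\widetilde V$ be the average of $NV$ over all translations of $\bT_n$. The \emph{truncated measure} is
$$d\tilde\mu={\rm const}\;e^{-W}dF,\qquad W=\frac{\|F\|_2^2}{8\pi\alpha}+\widetilde V.$$
It is translation invariant, so $\bar u_j=\E_{\tilde\mu}u_j$ is a translation-invariant kernel. By Lemma \ref{hessian} and \eqref{small}, we have $W''\geq1/(8\pi\alpha)$ if $\tau$ is small, for \emph{all} the allowed values of $\gm$ and $\zeta_j$. Apply \eqref{poincare} and \eqref{lip} to each entry of $F_j$ and of $u_j$. Since $\sum_y\omega(y)^{-2}<\infty$, we get
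\begin{equation}\label{fluctuation}
\E_{\tilde\mu}\big(|F_j|_x^2+|u_j-\bar u_j|_x^2\big)\leq C\alpha.
\end{equation}

\step{1}{Choice of the bare mass.} We show that there are a real number $m_*=m+O(\alpha)$ and numbers $\zeta_j=O(\alpha)$ such that, for $\gm=m_*$,
\begin{equation}\label{tuned}
\|\bar u_j-u_j^0\|_\omega\leq C\alpha,\qquad0\leq j\leq J.
\end{equation}

For each symmetry $O$ of the lattice fixing the origin, there is a unitary matrix $\Gamma_O$ with $\Gamma_O(\gamma\cdot p)\Gamma_O^{-1}=\gamma\cdot Op$. There is also a unitary $\Gamma$ with $\Gamma\overline{\gamma_\mu}\Gamma^{-1}=\gamma_\mu$ for all $\mu$. Both facts follow from the uniqueness of the irreducible representation of the Clifford algebra. Call a translation-invariant kernel $u$ \emph{symmetric} if
$$u(Ox)=\Gamma_Ou(x)\Gamma_O^{-1}\ \text{ for all }O,\qquad u(x)=\Gamma\,\overline{u(x)}\,\Gamma^{-1}.$$
The reflection of the $\nu$th axis is implemented by $\gamma_5\gamma_\nu$, and these four matrices generate all $4\times4$ matrices. For symmetric $u$ they commute with $\widehat u(0)$ and with each $\gamma_\mu\partial_\mu\widehat u(0)$, which are therefore scalars. Using also the permutations of the axes and $\Gamma$, we find
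$$\widehat u(p)=\mathsf m(u)+i\,\mathsf z(u)\,\gamma\cdot p+O(|p|^2),$$
where $\mathsf m(u)$ and $\mathsf z(u)$ are real and bounded by $C\|u\|_\omega$.

Let $\gm=m_0$ be real. Our construction is covariant under the maps $O$, and under complex conjugation combined with $F\to-F$. Hence $\tilde\mu$ is invariant under these maps. The kernels $\bar u_j$ and
$$b_j=\bar u_{j+1}-\cR_j(0,\bar u_j,\zeta_j)$$
are then symmetric. Expand $\cR_j(\xi_j)$ around $(0,\bar u_j,\zeta_j)$. The linear term has mean zero, so Lemma \ref{contraction} and \eqref{fluctuation} give
\begin{equation}\label{forcing}
\|b_j\|_\omega\leq C\alpha,\qquad 0\leq\E_{\tilde\mu}\Theta\leq C\alpha.
\end{equation}
These bounds hold for all parameters $(m_0,\zeta)\in[-1,1]\times[-\frac12,\frac12]^J$. By dominated convergence, $\E_{\tilde\mu}\Theta$ and the entries of $b_j$ are continuous in the parameters. Since $|b_j(x)|\leq C\omega(x)^{-2}$, the kernel $b_j$ is continuous for $\|\cdot\|_\omega$.

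The kernels $y_j=\bar u_j-u_j^0$ satisfy
\begin{equation}\label{mean_flow}
y_{j+1}=\cT_jy_j+\zeta_jD_{j+1}+r_j(y_j,\zeta_j)+b_j,
\end{equation}
where $r_j(y,\zeta)=\cR_j(0,u_j^0+y,\zeta)-u_{j+1}^0-\cT_jy-\zeta D_{j+1}$. We have $r_j(0,0)=0$. The derivative of $\cR_j(0,\cdot,\cdot)$ at the origin is $(y,\zeta)\mapsto\cT_jy+\zeta D_{j+1}$. So the derivative of $r_j$ has norm at most $C(\bar m+\|y\|_\omega+|\zeta|)$, with $C$ independent of $\bar m$.

We now regard the $b_j$ as given. We solve \eqref{mean_flow} for real $\zeta_j$ and symmetric $y_j$, under the conditions
$$y_0\ \text{is a multiple of the identity},\qquad\mathsf z(y_j)=0\ \text{ for all }j,\qquad\mathsf m(y_J)=0.$$
First replace $r_j+b_j$ by a given symmetric kernel $g_j$. Write $y_j=\nu_j+\iota_j$, with $\nu_j=\mathsf m(y_j)$ and $\widehat{\iota_j}(p)=O(|p|^2)$. By Lemma \ref{linear}, the terms of order zero and one in $p$ give
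$$\nu_j=L^{-1}\big(\nu_{j+1}-\mathsf m(g_j)\big),\qquad\zeta_j=-\nu_j\,\mathsf z(\cT_j1)-\mathsf z(g_j).$$
These determine $\nu_j$ and $\zeta_j$ backwards from $\nu_J=0$. The rest of the equation determines $\iota_j$ forwards from $\iota_0=0$, and
$$\|\iota_{j+1}\|_\omega\leq\tfrac12\|\iota_j\|_\omega+C\max_i\|g_i\|_\omega.$$
So the linear problem has a unique solution, bounded by $C\max_i\|g_i\|_\omega$ with $C$ independent of $J$ and $\bar m$. For $\bar m$ and $\alpha$ small, the contraction principle now solves \eqref{mean_flow}. The solution $(y',\zeta')$ is $O(\alpha)$ by \eqref{forcing}, and it depends continuously on $(b_j)$.

We have thus defined a continuous map
$$(m_0,\zeta)\mapsto\big(m+y_0'+\E_{\tilde\mu}\Theta,\ \zeta'\big)$$
of the parameter set into itself. By Brouwer's theorem it has a fixed point $(m_*,\zeta)$. At this point $\bar u_0=m_*-\E_{\tilde\mu}\Theta=u_0^0+y_0'$. By induction $\bar u_j=u_j^0+y_j'$ for all $j$, which proves \eqref{tuned}.

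\step{2}{Small changes of the bare mass.} We keep these $\zeta_j$ and take $\gm=m_0+i\eta\gamma_5$ as in \eqref{bare}. Then $|\gm-m_*|\leq C\alpha m^4$. By \eqref{K_sums}, replacing $m_*$ by $\gm$ at fixed $F$ changes $u_j$ by at most $CL^{2j}\alpha m^4$ at every site. Hence $\widetilde V$ changes by at most $C\sum_jn_j^4L^{2j}\alpha m^4\leq C\alpha m^4n^4$. The relative entropy of the two truncated measures is bounded by twice this number. By \eqref{talagrand}, they have a coupling with $\E|F-F'|_x^2\leq C\alpha^2m^4$ for every $x$. By \eqref{lip}, $\bar u_j$ changes by at most $CL^{2j}\alpha m^2\leq C\alpha$.

From now on, the flow and $\tilde\mu$ refer to this matrix $\gm$. We have shown that \eqref{tuned} still holds. With \eqref{fluctuation}, this gives \eqref{moments} under $\tilde\mu$, with $a=C\alpha$.

\step{3}{Comparison of $\mu$ with $\tilde\mu$.} The function $s_j(x)$ has mean $O(\sqrt\alpha)$ under $\tilde\mu$, and it is $C$-Lipschitz by \eqref{lip}. Therefore \eqref{concentration} gives
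$$\E_{\tilde\mu}\cN_{1/4}\leq2n^4e^{-c/\alpha}.$$
Let $\cV=-N\log|\det\bD|$, which is invariant under translations. The density $d\mu/d\tilde\mu$ is proportional to $e^{\widetilde V-\cV}$. It is bounded, so the entropy is finite. By Jensen's inequality and \eqref{det_bound}, and since $\log(1/\eta)\leq1/\alpha$ if $c_0\leq1$,
\begin{align*}
\Ent(\mu|\tilde\mu)&\leq\E_\mu(\widetilde V-\cV)-\E_{\tilde\mu}(\widetilde V-\cV)\\
&\leq CJ\,\E_\mu\cN_1+C\alpha^{-1}\E_{\tilde\mu}\cN_1+C.
\end{align*}
On the other hand, \eqref{counting} and \eqref{talagrand} give
$$\E_\mu\cN_1\leq\E_\mu\cN_{1/2}\leq\E_{\tilde\mu}\cN_{1/4}+C\alpha\Ent(\mu|\tilde\mu).$$
Since $\alpha J\leq\tau$ is small, the entropy can be absorbed on the left:
$$\Ent(\mu|\tilde\mu)\leq C\alpha^{-1}e^{-c/\alpha}n^4+C.$$
Recall that $n\geq e^{1/\alpha}$. We obtain a constant $c_1\in(0,1]$, independent of $c_0$, and a translation-invariant coupling $(F,\widetilde F)$ of $\mu$ and $\tilde\mu$, such that
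\begin{equation}\label{close}
\E|F-\widetilde F|_x^2\leq\rho,\qquad\E_\mu\cN_{1/2}\leq\rho\,n^4,\qquad\text{where }\rho=e^{-c_1/\alpha}.
\end{equation}
We will take $c_0$ small compared with $c_1$. By \eqref{small}, we may assume that
\begin{equation}\label{tiny}
L^{2J}\rho^{1/4}\leq\alpha.
\end{equation}
Then \eqref{lip} and \eqref{close} show that \eqref{moments} also holds under $\mu$, with $a=C\alpha$.

\step{4}{The covariance and the characteristic function.} Lemma \ref{one_loop} shows that $\cC_m$ is well defined, that it is comparable to $\alpha$ on $\cF_n$, and that \eqref{running} holds. Let $H=\E_{\tilde\mu}W''$. The conclusions of Lemma \ref{hessian} are preserved by the average over translations. Hence, on $\cF_n$,
\begin{equation}\label{H_inverse}
\|H-\cC_m^{-1}\|\leq C\alpha J,\qquad\|H^{-1}-\cC_m\|\leq C\alpha^3J.
\end{equation}
For $f\in\cF_n$, consider the centered variable
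$$\Xi=\langle\nabla W,H^{-1}f\rangle-\langle F,f\rangle.$$
Integration by parts gives $\E_{\tilde\mu}\nabla W\otimes\nabla W=H$ and $\E_{\tilde\mu}\nabla W\otimes F=1$. Therefore
\begin{equation}\label{identity}
\E_{\tilde\mu}\langle F,f\rangle^2-\langle f,H^{-1}f\rangle=\E_{\tilde\mu}\Xi^2.
\end{equation}
By \eqref{poincare} and Lemma \ref{hessian},
\begin{equation}\label{Xi}
\E_{\tilde\mu}\Xi^2\leq8\pi\alpha\,\E_{\tilde\mu}\|(W''-H)H^{-1}f\|_2^2\leq C\alpha^4J^2\|f\|_2^2.
\end{equation}
So the covariance of $\tilde\mu$ is $\cC_m+O(\alpha^3J)$.

Let $\varphi(t)=\E_{\tilde\mu}e^{it\langle F,f\rangle}$. Another integration by parts and \eqref{Xi} give
$$|\varphi'(t)+t\langle f,H^{-1}f\rangle\varphi(t)|\leq\E_{\tilde\mu}|\Xi|\leq C\alpha\|f\|_2.$$
We integrate up to $t=\alpha^{-1/2}$ and use \eqref{H_inverse}. This yields \eqref{gaussian} for $\tilde\mu$, without the last term.

These estimates extend to every 2-form $f$, since $\langle F,f\rangle=\langle F,\bP f\rangle$. Finally, \eqref{close} gives $\E\langle F-\widetilde F,f\rangle^2\leq\rho\|f\|_1^2$. For $c_0\leq c_1/4$, we obtain \eqref{gaussian} and the upper bound in \eqref{covariance}.

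\step{5}{The lower bound at all distances.} We shall prove that
\begin{equation}\label{true_hessian}
\|\E_\mu\cV''-N\Pi_m\|\leq C\alpha J.
\end{equation}
This is enough. Indeed, $H_\mu=(4\pi\alpha)^{-1}+\E_\mu\cV''$ then satisfies \eqref{H_inverse}. The identity \eqref{identity} does not use convexity, so it also holds for $\mu$ and $H_\mu$. It shows that the covariance of $\mu$ is at least $H_\mu^{-1}$, which is the Cram\'er-Rao inequality.

Both operators in \eqref{true_hessian} commute with translations. It therefore suffices to test their difference on real forms $f\in\cF_n$ with momenta $\pm k$. We normalize by $\|f\|_2^2=n^4$. Then $f$ is bounded by $C$, and its potential by $Cn$.

We first need a crude bound on the third derivative of $\cV$. By \eqref{eta_bound}, the operator $\bD^*\bD$ on $\Z^4$ is bounded below by $\eta^2$, and it has range two. We have
$$\cV=-\frac N2\sum_{x\in\bT_n}\sum_{z\in n\Z^4}\tr\log(\bD^*\bD)(x,x+z).$$
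The decay argument of Lemma \ref{one_step} bounds the kernel of $(\bD^*\bD+t)^{-1}$ by $C(\eta^2+t)^{-1}e^{-c\eta^2|x-y|}$. For the terms $z=0$ we use the axial gauge centered at $x$, in which the potential of $f$ grows at most linearly. The third derivative of each of these terms is then bounded by a fixed power of $1/\eta$. The terms $z\neq0$ contribute at most $n^C\eta^{-C}e^{-c\eta^2n}\leq1$, because $\eta^2n\geq\sqrt n$. Thus, for some constant $C_1$ independent of $c_0$,
$$\Big|\frac{d^3}{ds^3}\cV(F+sf)\Big|\leq C\eta^{-C_1}n^4.$$
Let $t=\rho^{1/4}$, and choose $c_0$ so that $c_0C_1\leq c_1/8$. Then
\begin{equation}\label{difference}
\cV''(F)(f,f)=\frac{\cV(F+tf)+\cV(F-tf)-2\cV(F)}{t^2}+O(\alpha n^4).
\end{equation}

By \eqref{lip} and \eqref{tiny}, adding $sf$ to $F$, with $|s|\leq t$, changes $\xi_j$ and $s_j$ by at most $C\alpha$ at every site. In particular $\cN_1(F+sf)\leq\cN_{1/2}(F)$. By \eqref{det_bound} and \eqref{close}, replacing $\cV$ by $NV$ on the right side of \eqref{difference} changes its expectation by at most
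$$Ct^{-2}(\alpha^{-1}\rho\,n^4+1)\leq C\alpha n^4.$$
The second difference quotient of $V$ is an average of $V''(F+sf)(f,f)$ over $|s|\leq t$. For each such $s$, the random field $F+sf$ satisfies \eqref{moments} under $\mu$, with $a=C\alpha$. Lemma \ref{hessian} now gives \eqref{true_hessian}. Since $J\leq\log(1/m)$, this ends the proof of Theorem \ref{thm_charge}.\qed

\subsection{Proof of Theorem \ref{thm_mass}}\label{proof_mass}
Let $Z_2=\prod_{j<J}(1+\zeta_j)$, so that $|\log Z_2|\leq C\alpha J$. We use the matrices \eqref{extended}. We have $(E^{-1})_{J0}=Z_2^{-1/2}L^{-J/2}\cQ$. For $i\geq1$, the block $(E^{-1})_{Ji}$ is a multiple of $Q_{J-1}\cdots Q_i$. Since $Q_jQ_j^*=1$, it follows that
$$(\cD^{-1})_{JJ}=Z_2^{-1}L^{-J}\cQ\,\bD^{-1}\cQ^*+\text{a multiple of the identity}.$$
Hence, for $0<|X-Y|\leq n_J/2$,
$$Z_2^{-1}S(X,Y)=e^{-iA_J(X,Y)}(\cD^{-1})_{JJ}(X,Y).$$
In the same way, \eqref{free_flow} gives $S_m^0(X,Y)=(D_J^m)^{-1}(X,Y)$.

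The operator $\cD^{-1}-\widetilde\cD^{-1}=-\cD^{-1}\Delta\widetilde\cD^{-1}$ has rank at most $4\cN_1$ and norm at most $C^J/\eta$. This bounds its Hilbert-Schmidt norm. By translation invariance, \eqref{close} and \eqref{small},
$$\E_\mu\big|(\cD^{-1}-\widetilde\cD^{-1})_{JJ}(X,Y)\big|^2\leq n_J^{-4}C^J\eta^{-2}\,\E_\mu\cN_1\leq(CL^4)^J\eta^{-2}\rho\leq\alpha,$$
because $c_0\leq c_1/4$ and $\tau$ is small.

By \eqref{pivots}, $(\widetilde\cD^{-1})_{JJ}$ is the inverse of $M_J$ on the torus. Its $(X,Y)$ entry differs from that of the inverse on $\Z^4$ by $O(e^{-cn_J})=O(\alpha)$. Finally, $e^{-iA_J(X,Y)}M_J^{-1}(X,Y)$ satisfies \eqref{local} as a function of $\xi_J$, and it equals $(D^m_J)^{-1}(X,Y)$ at $\xi_J^0$. Since \eqref{moments} holds under $\mu$ with $a=C\alpha$,
$$\E_\mu\big|e^{-iA_J(X,Y)}M_J^{-1}(X,Y)-(D^m_J)^{-1}(X,Y)\big|^2\leq C\,\E_\mu\langle\xi_J-\xi_J^0\rangle_X^2\leq C\alpha.$$
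This proves \eqref{electron}.\qed

\end{document}
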